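\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Compact relaxations for perfect matching]{The perfect matching polytope:
Compact relaxations around an arbitrary point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
No linear program of polynomial size describes the perfect matching polytope.
We show that one of size $n^{O(1/\epsilon)}$ describes it up to a dilation by
$1+\epsilon$ about any prescribed rational point of the polytope. The order of
this exponent is optimal. It follows that a perfect matching of minimum weight
is found by averaging the solutions of $\log_2(nW)$ compact linear programs
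and rounding, where $W$ bounds the weights. Earlier reductions of this kind,
beginning with that of Barahona, used polynomially many programs. The
approximation theorem holds for the cut polyhedron of every proper function.
\end{abstract}

\maketitle

\section{Introduction}

Weighted matching is the standard example of a tractable problem whose natural
linear program has exponential size. Let $G=(V,E)$ be a graph with $m$ edges
and an even number $n$ of vertices. For $S\subset V$ and $y\in\mathbb R^E$, let
$\delta S$ be the set of edges with exactly one end in $S$, and let
$y(\delta S)$ be the sum of $y$ over these edges. By a theorem of
Edmonds~\cite{Ed}, the convex hull $P$ of the perfect matchings of $G$ is given
by
\begin{equation}\label{eq:edmonds}
 y\geq 0,\qquad y(\delta\{v\})=1\ \ (v\in V),\qquad
 y(\delta S)\geq 1\ \ (|S|\mbox{ odd}).
\end{equation}
An {\it extended formulation} of a polyhedron is a linear system, possibly in
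more variables, whose solution set projects onto the polyhedron. Its {\it size}
is its number of inequalities, and it is {\it compact} if this size is
polynomial in $n$. Answering a question of Yannakakis~\cite{Ya},
Rothvoss~\cite{Ro} proved that $P$ requires size $2^{\Omega(n)}$ when $G$ is
complete.

Two questions survive this lower bound. How closely can a compact formulation
approximate $P$? How short a sequence of compact programs will optimize over
$P$? Our answer to the first is the following.

\begin{thm}\label{thm:approx}
Let $x$ be any rational point of $P$ and let $k\geq2$ be an integer. There is a
polytope $Q_k(x)$ with
\begin{equation}\label{eq:sandwich}
 P\ \subset\ Q_k(x)\ \subset\ x+\frac{k}{k-1}\,(P-x)
\end{equation}
which has an extended formulation of size $n^{O(k)}$. The polytopes $P$ and
$Q_k(x)$ coincide on the region $y\geq x/k$. For fixed $k$, the formulation can
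be computed from $x$ in polynomial time.
\end{thm}

For the polytope of all matchings, dilated about the origin, such a statement
is classical: keep only the odd sets with $O(k)$ vertices. Braun and
Pokutta~\cite{BP} and Sinha~\cite{Si} proved the corresponding lower bounds.
That recipe does not work about a general point $x$, where exponentially many
large odd sets may be tight or nearly tight. The result closest to ours is due
to Ventura and Eisenbrand~\cite{VE}. They gave a compact formulation for the
inequalities that are exactly tight at a vertex of $P$.

The second question goes back to Barahona~\cite{Ba}, who reduced weighted
matching to $O(m^2\log n)$ compact programs. Ventura and Eisenbrand obtained a
simpler reduction from their theorem, and the cutting plane method of
Chandrasekaran, V\'egh, and Vempala~\cite{CVV} solves $O(n\log n)$ programs.
All such bounds known to us are at least linear in $n$.
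Theorem~\ref{thm:approx} makes the number logarithmic.

\begin{thm}\label{thm:rounds}
Let $G$ be complete, with integer weights $0\leq c_e\leq W$, where $W\geq1$.
Let $x_0$ be any perfect matching, and define
$$
 x_{i+1}\ :=\ \tfrac12(x_i+y_i),\qquad
 \mbox{where $y_i$ minimizes $c\cdot y$ over $Q_2(x_i)$.}
$$
For $N=\lfloor\log_2(nW)\rfloor$, the point $x_N$ lies in $P$ and its weight
exceeds the minimum by less than $1$. A perfect matching of minimum weight is
obtained from $x_N$ by linear algebra and minimum cut computations.
\end{thm}

For instance, give weight $0$ to the edges of a graph and weight $1$ to its
non-edges. Then $\lfloor\log_2n\rfloor$ compact programs lead to a maximum
matching of that graph.

Section~\ref{sec:cuts} studies the cuts that are small with respect to a
feasible point. We work there with an arbitrary proper function, of which
parity is one example. Section~\ref{sec:flows} shows that polynomially many
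flows imply the inequalities of all these cuts. Section~\ref{sec:matching}
deduces both theorems and shows that the size in Theorem~\ref{thm:approx} is
optimal up to the constant in the exponent. Section~\ref{sec:further} describes
what remains open.

\section{Small cuts at a feasible point}\label{sec:cuts}

\subsection{Proper functions}
In this section and the next, $n$ may have either parity. Following Goemans and
Williamson~\cite{GW}, a function $f\colon 2^V\to\{0,1\}$ is {\it proper} if
$$
 f(V)=0,\qquad f(S)=f(V\setminus S),\qquad
 f(A\cup B)\leq\max\{f(A),f(B)\}
$$
for all $S$ and all disjoint $A,B$. Its {\it cut polyhedron} is
$$
 D_f\ :=\ \{y\in\mathbb R^E_{\geq0}\mid y(\delta S)\geq f(S)
 \mbox{ for all }S\subset V\}.
$$
When $n$ is even and $f(S)$ is the parity of $|S|$, the degree equations cut
$P$ out of $D_f$. The parity of $|S\cap T|$, for $|T|$ even, gives the $T$-join
polyhedron. More generally, label the vertices by elements of an abelian group
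with total sum zero, and let $f(S)=1$ when the labels in $S$ have nonzero sum.

Fix a proper function $f$ and a rational point $x\in D_f$. We regard $x$ as a
vector of capacities. Let $\lambda(u,v)$ be the least value of $x(\delta S)$
over the sets $S$ separating $u$ from $v$.

\begin{prop}[Gomory and Hu~\cite{GH}]\label{prop:GH}
There is a weighted tree on $V$, computable in polynomial time, with the
following properties. Deleting a tree edge leaves two components $S$ and
$V\setminus S$, and the weight of that edge is $x(\delta S)$. For all $u\neq v$,
the least weight on the tree path from $u$ to $v$ is $\lambda(u,v)$.
\end{prop}

The use of this tree for odd cuts is due to Padberg and Rao~\cite{PR}, and its
use for proper functions to Gabow, Goemans, and Williamson~\cite{GGW}.

\subsection{Atoms and clusters}
We cut the tree at two different levels.

\begin{defn}
The {\it atoms} of $x$ are the vertex sets of the components left by deleting
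the tree edges of weight less than $1$. The {\it clusters} are those left by
deleting the tree edges of weight less than $1/4$. A set $S$ {\it splits} a set
$A$ if both $A\cap S$ and $A\setminus S$ are nonempty. A cluster is
{\it active} for $S$ if it contains an atom that $S$ splits.
\end{defn}

Every cluster is a union of atoms. The atoms that $S$ does not split have no
influence on $f(S)$.

\begin{lem}\label{lem:atoms}
If $U$ is a union of atoms and $S$ is disjoint from $U$, then
$f(S\cup U)=f(S)$.
\end{lem}

\begin{proof}
Let $A$ be an atom. Each tree edge leaving $A$ has weight less than $1$. Its
far side $B$ therefore has $x(\delta B)<1$, and $f(B)=0$ because $x\in D_f$.
These sets $B$ partition $V\setminus A$, so $f(A)=f(V\setminus A)=0$. Hence
$f(U)=0$, and so $f(S\cup U)\leq f(S)$. For the other inequality,
$V\setminus S$ is the disjoint union of $U$ and $V\setminus(S\cup U)$. Thus
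$f(S)=f(V\setminus S)\leq f(S\cup U)$.
\end{proof}

\begin{ex}\label{ex:paths}
Let $q>8$, and join two vertices $s,t$ by $q$ paths $s\,a_i\,b_i\,t$. Give the
edges $a_ib_i$ the value $1-1/q$ and all other edges the value $1/q$. This
point $x$ is the average of the $q$ perfect matchings. Each of the $2^q$ odd
sets
$$
 \{s\}\cup\bigcup_{i\in I}\{a_i,b_i\},\qquad I\subset\{1,\ldots,q\},
$$
is tight at $x$, so we cannot hope to list the small cuts. Here the atoms and
the clusters are the pairs $\{s,t\}$ and $\{a_i,b_i\}$. All of these $2^q$ sets
have the single active cluster $\{s,t\}$, and all meet it in $\{s\}$.
\end{ex}

\subsection{Few clusters are active}
A {\it trace} is a pair $(Z,A)$, where $Z$ is a cluster and
$\emptyset\neq A\subsetneq Z$. Its {\it value} is
$$
 \kappa(Z,A)\ :=\ \min\{x(\delta R)\mid R\subset V,\ R\cap Z=A\}.
$$
This is at least $1/4$, and it is at least $1$ when $A$ splits an atom.

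\begin{lem}\label{lem:active}
Suppose that the active clusters of $S$ are $Z_1,\ldots,Z_t$, with $t\geq1$.
Then
$$
 t\ \leq\ \sum_{i=1}^t\kappa(Z_i,S\cap Z_i)\ \leq\ 2\,x(\delta S)-1.
$$
\end{lem}

\begin{proof}
Each term of the sum is at least $1$, which is the first inequality.

For the second, delete tree edges one at a time. Whenever a component contains
two of the $Z_i$, delete an edge of weight less than $1/4$ on the path between
them. No cluster is ever divided. After $t-1$ deletions we have a partition
$V_1,\ldots,V_t$ of $V$ with $Z_i\subset V_i$.

Call an edge of $G$ {\it external} if its ends lie in different parts. The tree
path between its ends contains a deleted edge, so it lies in the cut belonging
to that deleted edge. The external edges thus have total capacity at most
$(t-1)/4$.

Set $R_i:=S\cap V_i$, so that $R_i\cap Z_i=S\cap Z_i$. An external edge lies in
at most two of the cuts $\delta R_i$. Any other edge lies in at most one of
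them, and only if it lies in $\delta S$. Therefore
\begin{equation}\label{eq:sum}
 \sum_{i=1}^t\kappa(Z_i,S\cap Z_i)\ \leq\ \sum_{i=1}^t x(\delta R_i)
 \ \leq\ x(\delta S)+\frac{t-1}{2}.
\end{equation}
The left side is at least $t$, so $(t-1)/2\leq x(\delta S)-1$. Substituting
this into~\eqref{eq:sum} completes the proof.
\end{proof}

\subsection{Few traces are small}
We use two classical results.

\begin{prop}[Lov\'asz~\cite{Lo}; see also Mader~\cite{Ma}]\label{prop:split}
Let $v$ be a vertex of a multigraph in which all degrees are even. The edges at
$v$ can be paired so that replacing each pair $uv,vw$ by an edge $uw$, and
discarding loops, preserves the edge-connectivity between any two vertices
other than $v$.
\end{prop}

\begin{prop}[Karger and Stein~\cite{KS}]\label{prop:KS}
Let $H$ be a connected multigraph on $s\geq2$ vertices, and let $\alpha$ be a
positive integer. At most $s^{2\alpha}$ unordered bipartitions of its vertices
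give a cut whose size is at most $\alpha$ times the minimum.
\end{prop}

Combining splitting-off with the contraction method is a known device; see, for
example, the work of N\"agele and Zenklusen~\cite{NZ} on cuts with congruence
conditions. Here it gives the following count.

\begin{lem}\label{lem:traces}
For each positive integer $a$, at most $2n^{8a}$ traces have value at most $a$.
They can be listed using $n^{O(a)}$ minimum cut computations.
\end{lem}

\begin{proof}
Fix a cluster $Z$ with $|Z|\geq2$. Choose $L>0$ so that every $Lx_e$ is an even
integer, and replace each edge $e$ by $Lx_e$ parallel copies. Apply
Proposition~\ref{prop:split} to the vertices outside $Z$ in turn. Degrees remain
even, and we obtain a multigraph $H$ on $Z$ whose minimum cut has size at least
$L/4$.

Replacing $uv,vw$ by $uw$ enlarges no cut. Hence at most $L\kappa(Z,A)$ edges of
$H$ leave $A$. A trace on $Z$ of value at most $a$ therefore gives a cut of $H$
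within a factor $4a$ of the minimum. By Proposition~\ref{prop:KS}, there are at
most $2|Z|^{8a}$ such traces. Summing over the clusters gives the bound.

We do not need $H$ to list the traces. Write $Z=\{z_1,\ldots,z_s\}$, and let
$\mathcal L_j$ consist of the sets $R\cap\{z_1,\ldots,z_j\}$ with
$x(\delta R)\leq a$. One minimum cut computation tests membership in
$\mathcal L_j$. Every member of $\mathcal L_j$ extends to a member of
$\mathcal L_s$, so $|\mathcal L_j|\leq 2|Z|^{8a}+2$. We obtain
$\mathcal L_{j+1}$ by testing the two extensions of each member of
$\mathcal L_j$.
\end{proof}

\section{A relaxation by flows}\label{sec:flows}

\subsection{The general theorem}
Theorem~\ref{thm:approx} will follow from a statement about all proper
functions.

\begin{thm}\label{thm:main}
Let $f$ be proper, let $x\in D_f$ be rational, and let $k\geq2$ be an integer.
There is a polyhedron $R_k(x)\subset\mathbb R^E_{\geq0}$ with the following
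properties.
\begin{enumerate}
\item[(i)] $D_f\subset R_k(x)$.
\item[(ii)] Every $y\in R_k(x)$ satisfies $y(\delta S)\geq f(S)$ for all $S$
with $x(\delta S)<k$.
\item[(iii)] $R_k(x)$ has an extended formulation of size at most
$m+2m\cdot3^{4k}n^{32k}$, with all coefficients in $\{0,\pm1\}$.
\end{enumerate}
The formulation can be found using $n^{O(k)}$ minimum cut computations and
evaluations of $f$.
\end{thm}

We will sort the cuts into families, and use one flow for each family.

\begin{defn}
A {\it pattern} $\pi$ is a nonempty set of traces $(Z_1,A_1),\ldots,(Z_t,A_t)$
on distinct clusters. Set $Z_\pi:=\bigcup Z_i$ and $A_\pi:=\bigcup A_i$. The
{\it family} of $\pi$ consists of all sets $A_\pi\cup U$, where $U$ is a union
of atoms disjoint from $Z_\pi$. The pattern is {\it admissible} if
$$
 f(A_\pi)=1\qquad\mbox{and}\qquad
 \sum_{i=1}^t\lceil\kappa(Z_i,A_i)\rceil\ \leq\ 4k.
$$
\end{defn}

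Orient the edges of $G$ arbitrarily. For $\varphi\in\mathbb R^E$, let
$\partial\varphi(S)$ be the sum of $\varphi$ over the edges leaving $S$, minus
its sum over the edges entering $S$. To a pattern $\pi$ we attach new variables
$\varphi^\pi\in\mathbb R^E$ and the system
\begin{equation}\label{eq:flow}
\begin{array}{ll}
 -y_e\leq\varphi^\pi_e\leq y_e&\mbox{for every }e\in E,\\[2pt]
 \partial\varphi^\pi(A_\pi)=1,\\[2pt]
 \partial\varphi^\pi(B)=0&\mbox{for every atom $B$ disjoint from }Z_\pi.
\end{array}
\end{equation}

\begin{lem}\label{lem:flow}
Let $y\geq0$. The system~\eqref{eq:flow} has a solution if and only if
$y(\delta S)\geq1$ for every $S$ in the family of $\pi$.
\end{lem}

\begin{proof}
Contract $A_\pi$ to a source and the nonempty set $Z_\pi\setminus A_\pi$ to a
sink. Contract each atom outside $Z_\pi$ to its own vertex. The
system~\eqref{eq:flow} asks for a unit flow from the source to the sink, with
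capacities $y$. The cuts separating source from sink are exactly those given by
the family of $\pi$. Now apply the max-flow min-cut theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $R_k(x)$ be the set of $y\geq0$ for which~\eqref{eq:flow} is solvable for
every admissible pattern.

For (i), let $\pi$ be admissible. By Lemma~\ref{lem:atoms}, every $S$ in its
family has $f(S)=f(A_\pi)=1$. Lemma~\ref{lem:flow} then shows
that~\eqref{eq:flow} is solvable for every $y\in D_f$.

For (ii), suppose that $f(S)=1$ and $x(\delta S)<k$. By
Lemma~\ref{lem:atoms}, $S$ is not a union of atoms. So it has active clusters
$Z_1,\ldots,Z_t$ with $t\geq1$. Let $\pi$ consist of the traces
$(Z_i,S\cap Z_i)$. As $S$ splits no atom outside $Z_\pi$, it lies in the family
of $\pi$, and $f(A_\pi)=f(S)=1$. By Lemma~\ref{lem:active},
$$
 \sum_{i=1}^t\lceil\kappa(Z_i,S\cap Z_i)\rceil
 \ \leq\ t+\sum_{i=1}^t\kappa(Z_i,S\cap Z_i)
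 \ \leq\ 4\,x(\delta S)-2\ <\ 4k.
$$
Thus $\pi$ is admissible, and Lemma~\ref{lem:flow} gives $y(\delta S)\geq1$ for
all $y\in R_k(x)$.

For (iii), order the traces of an admissible pattern and let $a_i$ be the value
of the $i$th trace, rounded up. Then $(a_1,\ldots,a_t)$ is a composition of an
integer $b\leq4k$. By Lemma~\ref{lem:traces}, at most $2^tn^{8b}$ patterns give
this composition. The number of admissible patterns is therefore at most
$$
 \sum_{b=1}^{4k}\sum_{t=1}^b\binom{b-1}{t-1}2^tn^{8b}
 \ =\ \sum_{b=1}^{4k}2\cdot3^{b-1}n^{8b}\ \leq\ 3^{4k}n^{32k}.
$$
Each pattern contributes $2m$ inequalities, and $y\geq0$ contributes $m$. The
same count bounds the number of candidates formed from the lists of
Lemma~\ref{lem:traces}. We test each candidate with one evaluation of $f$.
\end{proof}

\subsection{Moving towards the relaxation}
The inequalities that $R_k(x)$ omits have a large slack at $x$. We can therefore
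move most of the way from $x$ to any point of $R_k(x)$ without violating them.

\begin{cor}\label{cor:step}
Let $f$, $x$, and $k$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item[(i)] If $y\in R_k(x)$ and $y\geq x/k$, then $y\in D_f$.
\item[(ii)] If $y\in R_k(x)$, then $x':=\frac1kx+(1-\frac1k)y$ lies in $D_f$.
\item[(iii)] Let $c\geq0$, and let $\mu$ be the minimum of $c$ over $D_f$. If
$y$ minimizes $c$ over $R_k(x)$, then
$c\cdot x'-\mu\leq\frac1k(c\cdot x-\mu)$.
\end{enumerate}
\end{cor}

\begin{proof}
For (i), Theorem~\ref{thm:main}(ii) covers the sets with $x(\delta S)<k$. For
any other set, $y(\delta S)\geq x(\delta S)/k\geq1$. For (ii), both $x$ and $y$
lie in $R_k(x)$, so $x'$ does too. Since $x'\geq x/k$, part (i) applies. For
(iii), the inclusion $D_f\subset R_k(x)$ gives $c\cdot y\leq\mu$.
\end{proof}

Working on the segment between a feasible point and the optimum of a relaxation
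is the idea of the in-out method of Ben-Ameur and Neto~\cite{BN}. What
Theorem~\ref{thm:main} supplies is a guarantee that a fixed fraction of this
segment is feasible.

If $D_f$ is nonempty, then it contains the vector of all ones. Starting there,
$\lceil\log_2(1/\epsilon)\rceil$ compact programs minimize $c$ over $D_f$ with
error at most $\epsilon\sum_ec_e$, for any $0<\epsilon<1$. This holds for every
proper function, even one given by an oracle.

\begin{rem}
A shorter step allows a smaller formulation. Define the clusters with $2/5$ in
place of $1/4$. Then~\eqref{eq:sum} gives $t\leq x(\delta S)+\frac45(t-1)$, so a
set with $x(\delta S)<6/5$ has at most one active cluster. Its trace has value
less than $3\cdot\frac25$. By the proof of Lemma~\ref{lem:traces}, there are at
most $2n^6$ such traces. This gives a formulation of size $O(mn^6)$ for which
Corollary~\ref{cor:step} holds with $k=6/5$.
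\end{rem}

\section{Perfect matchings}\label{sec:matching}

\subsection{Approximation about a point}
Now let $n$ be even and let $f(S)$ be the parity of $|S|$.

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Let $Q_k(x)$ consist of the points of $R_k(x)$ that satisfy the degree equations
in~\eqref{eq:edmonds}. Theorem~\ref{thm:main} gives its size, its construction,
and the inclusion $P\subset Q_k(x)$. By Corollary~\ref{cor:step}(i), the two
polytopes agree where $y\geq x/k$.

Given $y\in Q_k(x)$, the point $x'$ of Corollary~\ref{cor:step}(ii) lies in
$D_f$ and satisfies the degree equations, so $x'\in P$. Since
$y=x+\frac{k}{k-1}(x'-x)$, the second inclusion in~\eqref{eq:sandwich} follows.
\end{proof}

\begin{ex}
Suppose that $x$ is a perfect matching $M$. Its atoms and clusters are the edges
of $M$. A pattern with one trace selects an edge $uv$ of $M$, and
\eqref{eq:flow} asks for a unit flow from $u$ to $v$ after the other edges of
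$M$ are contracted. These flows express the odd set inequalities tight at $M$,
which are the ones treated in~\cite{VE}. Patterns with $3,5,\ldots$ traces
express those that $M$ crosses $3,5,\ldots$ times.
\end{ex}

\subsection{Logarithmically many programs}
The final rounding is the usual passage from a feasible point to a vertex. We
include it for completeness.

\begin{lem}\label{lem:round}
Given a rational point $x\in P$ and weights $c$, a perfect matching of weight at
most $c\cdot x$ can be found in polynomial time by linear algebra and minimum
cut computations.
\end{lem}

\begin{proof}
Keep a list of constraints from~\eqref{eq:edmonds} that hold with equality at
$x$, beginning with the degree equations. While its rank is less than $m$, use
Cramer's rule to choose a nonzero integer vector $d$ in its kernel, with
$c\cdot d\leq0$. Let $\theta\geq0$ be maximal with $x+\theta d\in P$.

Each inequality $a\cdot y\geq b$ of~\eqref{eq:edmonds} with $a\cdot d<0$ gives a
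ratio $(a\cdot x-b)/|a\cdot d|$, and $\theta$ is the least of these ratios. They
all have polynomial bit length. By~\cite{PR}, minimum cut computations test
membership in $P$ and return a violated inequality when there is one. Bisection
along the ray, to a precision finer than the gap between distinct ratios, thus
finds an inequality attaining $\theta$.

Add this inequality to the list and replace $x$ by $x+\theta d$. The rank
increases because $a\cdot d\neq0$, and the weight does not increase. The common
denominator of $x$ is multiplied by at most $|a\cdot d|$, so bit lengths remain
polynomial. After at most $m$ steps, $x$ is a vertex of $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rounds}]
Let $\mu$ be the minimum weight of a perfect matching. If $x_i\in P$, then
$x_{i+1}\in P$ by~\eqref{eq:sandwich} with $k=2$. Since $P\subset Q_2(x_i)$, we
also have $c\cdot y_i\leq\mu$. Hence each step at least halves
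$c\cdot x_i-\mu$. Initially this gap is at most $nW/2$, so
$$
 c\cdot x_N-\mu\ \leq\ \frac{nW}{2^{N+1}}\ <\ 1.
$$
Lemma~\ref{lem:round} gives a perfect matching of weight less than $\mu+1$. As
the weights are integers, it is optimal.

The constraints of each program have coefficients $0,\pm1$. We may therefore
take each $y_i$ to be rational of bit length polynomial in $n$. The points $x_i$
then have bit length polynomial in $n$ and $\log W$.
\end{proof}

A graph that is not complete is handled by giving its non-edges the weight $nW$.
Using $Q_k$ in place of $Q_2$ divides the number of programs by about
$\log_2k$.

\subsection{The exponent is optimal}
Let $M_n$ be the convex hull of all matchings of the complete graph $K_n$.

\begin{prop}[Sinha~\cite{Si}]\label{prop:sinha}
There is a constant $\alpha>0$ such that, for $2/n\leq\epsilon\leq1$, every
extended formulation of a polytope $K$ with
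$M_n\subset K\subset(1+\epsilon)M_n$ has size at least
$\binom{n}{\lfloor\alpha/\epsilon\rfloor}$.
\end{prop}

\begin{cor}
Let $P$ be the perfect matching polytope of $K_{2n}$, let $x$ be a vertex of
$P$, and let $2\leq k\leq n/2$. Every extended formulation of a polytope
satisfying~\eqref{eq:sandwich} has size at least
$\binom{n}{\lfloor\alpha(k-1)\rfloor}$.
\end{cor}

\begin{proof}
Choose one end of each edge of $x$, and project onto the edges joining the $n$
chosen vertices. This maps $P$ onto $M_n$ and maps $x$ to $0$. Apply
Proposition~\ref{prop:sinha} with $\epsilon=1/(k-1)$.
\end{proof}

\section{Further remarks}\label{sec:further}

\subsection{Limits of the method}
The feasibility of $x$ in Theorem~\ref{thm:main} cannot be dropped. For $x=0$,
properties (i) and (ii) would force $R_k(x)=D_f$, and then (iii) would
contradict the theorem of Rothvoss.

Nor does every tractable polyhedron have such approximations. The
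inclusions~\eqref{eq:sandwich} imply that $P$ and $Q_k(x)$ have the same cone of
feasible directions at $x$. Walter and Weltge~\cite{WW} showed that for the
dominant of the $T$-cuts, which is the blocker of the $T$-join polyhedron, this
cone can require an extended formulation of exponential size.

\subsection{Further questions}
We have determined the size needed for~\eqref{eq:sandwich} up to a constant in
the exponent. We prove no corresponding lower bound on the number of programs in
Theorem~\ref{thm:rounds}. That theorem also does not improve the running time of
matching algorithms, since its programs are large.

\medskip\noindent{\bf Question 1: }
Can a fixed dilation factor in~\eqref{eq:sandwich} be achieved by a formulation
of size nearly linear in $m$?

\medskip\noindent{\bf Question 2: }
Is there a variant of the iteration in Theorem~\ref{thm:rounds} whose number of
steps is polylogarithmic in $n$ and independent of the weights?

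\end{document}
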